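\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\bR{{\mathbb R}}
\def\bP{{\mathbb P}}
\def\bE{{\mathbb E}}
\def\calE{{\mathcal E}}
\def\calG{{\mathcal G}}
\def\calX{{\mathcal X}}
\def\1{{\mathbf 1}}
\def\eps{\varepsilon}

\begin{document}

\title[Asymptotics for dial-a-ride routes]{Asymptotics for shortest dial-a-ride routes\\ through random points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 60D05; Secondary: 60F15, 90C27}

\begin{abstract}
A bus must take $n$ passengers from random origins to random destinations. In 1978 Stein proposed a formula for the asymptotic length of its shortest route. In 1985 Haimovich refuted the formula and left open whether the rescaled length converges at all. We prove that it converges almost surely to a positive constant, in every dimension $d\geq2$ and for every compactly supported joint density of origin and destination. The proof combines a discretization of time and space with an entropy argument and the method of bounded differences.
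\end{abstract}

\maketitle

\section{Introduction}

\subsection{Some history}
Beardwood, Halton and Hammersley \cite{BHH} proved that the shortest tour through $n$ independent uniform points of a bounded region $A\subseteq\bR^d$ has length $(\beta_d|A|^{1/d}+o(1))n^{(d-1)/d}$ almost surely. Their argument cuts the region into cubes and joins the optimal tours of the cubes. It has since been extended to many other problems \cite{R93,Y98}.

Stein \cite{S78} considered a bus that must collect $n$ passengers at random origins and deliver each of them to a random destination. For a planar region he claimed that the length of the shortest route, divided by $\sqrt n$, converges to $\frac43\sqrt2\,\beta_2|A|^{1/2}$. Haimovich \cite{H85} refuted this claim and recorded the existence of a limit as an open question. We answer that question.

The difficulty is that each passenger ties together two distant places, so cutting the region does not cut the problem into smaller copies of itself. The constraints form a sparse random graph that is unrelated to the geometry. On such graphs, limits are usually obtained by interpolation \cite{GT02,BGT13}. That method needs a convexity property of the interaction (see \cite[Section 4]{G26}), and we know of none for the constraint that an origin precedes its destination. We therefore compare systems of different sizes in another way.

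\subsection{The dial-a-ride model}
Fix $d\geq2$ and put $q:=(d-1)/d$. The \emph{requests} $(X_i,Y_i)$, $i\geq1$, are i.i.d.\ with a density $f$ on $[0,1]^d\times[0,1]^d$. Any other bounded region reduces to this one by scaling. The points $X_i$ and $Y_i$ are the \emph{stops}. A \emph{route} is a polygonal path through the $2n$ stops of the first $n$ requests that visits $X_i$ before $Y_i$ for every $i\leq n$. Let $L_n$ be the length of a shortest route. Requiring the route to start and end at a depot would change $L_n$ by a bounded amount.

We shall often use Few's bound \cite{F55}: any $m$ points of a $d$-dimensional cube of side $h$ lie on a closed tour of length at most $Chm^q$. It gives $L_n\leq Cn^q$. Extra requests can be served at the end of a route, first all origins and then all destinations. Hence
\begin{equation}\label{holder}
\text{adding, deleting or replacing $m$ requests changes $L_n$ by at most $Cm^q$.}
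\end{equation}

\subsection{The main result}

\begin{theorem}\label{main}
For every density $f$ there is a constant $\gamma(f)\in(0,\infty)$ such that
\[
\lim_{n\to\infty}\frac{L_n}{n^{q}}=\gamma(f)\qquad\text{almost surely and in }L^1 .
\]
Moreover:
\begin{itemize}
\item for each $\eps>0$ there is $c>0$ with $\bP(|n^{-q}L_n-\gamma(f)|>\eps)\leq e^{-cn}$ for all large $n$;
\item $|\gamma(f)-\gamma(f')|\leq C\|f-f'\|_1^{q}$, where $C$ depends only on $d$;
\item $\gamma(f)$ is unchanged if $[0,1]^d$ is divided into $r^d$ equal cubes and these are permuted by translations, in the same way for origins and destinations.
\end{itemize}
\end{theorem}

The proof gives no formula for $\gamma(f)$ and no useful rate of convergence for the mean.

\subsection{A consequence of Theorem \ref{main}}
In Stein's setting the limit depends on the region only through its volume.

\begin{corollary}\label{cor}
There is $\gamma_d\in[2^q\beta_d,2\beta_d]$ with the following property. If origins and destinations are independent and uniform on a bounded measurable set $A\subseteq\bR^d$ of positive volume, then $n^{-q}L_n\to\gamma_d|A|^{1/d}$ almost surely.
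\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\gamma_d$ be the limit for the unit cube. A route visits $2n$ independent uniform points, and it can be built from a tour of the origins and a tour of the destinations. This gives the two bounds. By scaling, we may assume that $A\subseteq[0,1]^d$. There are sets $A_r$, each a union of $t_r^d$ cubes of the grid of side $1/r$ for some integer $t_r$, such that $|A\triangle A_r|\to0$. Permuting the grid cubes turns $A_r$ into a cube of side $t_r/r$. The limit for $A_r$ is therefore $\gamma_dt_r/r$, and the result follows from the continuity of $\gamma$.
\end{proof}

\section{From routes to spins via time slots}\label{geo}
We first describe the abstract problem to which the routes will be reduced. Fix finite sets $S$ and $J$, a probability measure $p$ on $J$, an integer $\alpha\geq1$, and functions $g_0:S\to\bR$ and $g:J\times S\times S\to\bR$. Let $V$ be a set of $N$ vertices. An \emph{edge} is a triple $e=(u,v,j)\in V\times V\times J$, and $j$ is its \emph{mark}. Let $\mu$ be the law under which $u,v,j$ are independent, $u$ and $v$ are uniform, and $j$ has law $p$. For $\sigma\in S^V$ write $g(e,\sigma):=g(j,\sigma_u,\sigma_v)$. For a list $G$ of edges put
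\[
\calE(\sigma,G):=\sum_{v\in V}g_0(\sigma_v)+\sum_{e\in G}g(e,\sigma),\qquad U(G):=\min_\sigma\calE(\sigma,G).
\]
Let $u_N:=\bE U(G)$, where $G$ consists of $\alpha N$ independent edges of law $\mu$.

\begin{proposition}\label{spin}
The sequence $u_N/N$ converges.
\end{proposition}

The proof is in Section \ref{blocks}. We shall also need the bounded differences inequality \cite{M89}: if a function $F$ of $m$ independent variables changes by at most $c$ when one variable is changed, then
\begin{equation}\label{azuma}
\log\bE e^{t(F-\bE F)}\leq t^2mc^2/8\qquad(t\in\bR).
\end{equation}

\subsection{Time slots and the discretized model}
Divide $[0,1]^d$ into $r^d$ equal cubes, called \emph{districts}. For the rest of this section, $f$ is constant on each product of two districts, and $C$ depends only on $d$, $r$ and $\sup f$.

The first lemma says that a coarse clock is enough to order the two stops of most requests. Its proof is a count of lattice animals, as in \cite{CGGK}.

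\begin{lemma}\label{slots}
For each $\theta>0$ there is an integer $\kappa$ such that the following holds with probability tending to one. If a shortest route is cut into $\kappa$ arcs of equal length, then at most $\theta n$ requests have both stops on the same arc.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{slots}]
Tile $\bR^d$ by cubes of side $n^{-1/d}$. Each arc has length at most $Cn^q/\kappa$. For large $n$ it is therefore covered by a connected union of at most $Cn/\kappa$ closed tiles, which has volume at most $C/\kappa$. The number of possible sequences $A_1,\dots,A_\kappa$ of such unions is at most $(Cn)^\kappa e^{Cn}$. For a fixed sequence, a request lies in $\bigcup_tA_t\times A_t$ with probability at most $C/\kappa$. The probability that more than $\theta n$ requests do so is at most $2^n(C/\kappa)^{\theta n}$. A union bound proves the lemma when $\kappa$ is large.
\end{proof}

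Fix $\lambda>0$ and positive integers $\kappa,\alpha,s$. For an integer $w$ put
\[
N:=w^d,\qquad n:=\alpha N,\qquad h:=1/(rw).
\]
Divide each district into $N$ \emph{cells} of side $h$, indexed by $V$, and divide each cell into $s^d$ equal cubes, called \emph{sites}. A vertex $v\in V$ then stands for $r^d$ cells, one in each district. The sites of these cells are indexed by a set $\Sigma$ that does not depend on $v$ or $w$.

A spin is a map from $\Sigma$ to $\{0,1,\dots,\kappa\}$. A configuration $\sigma$ thus gives each site a \emph{label}, which we think of as the time slot in which the bus visits it. The label $0$ means that the site is not visited. For a cell and a label $t\geq1$, consider the shortest closed tour through the centres of the sites of that cell that carry the label $t$. Let $h\,g_0(\sigma_v)$ be the sum of the lengths of these tours, over all $t\geq1$ and all cells of $v$.

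A request defines an edge $(u,v,j)$. Here $u$ and $v$ index the cells of its origin and destination, and $j\in J:=\Sigma^2$ indexes the two sites. These edges are i.i.d.\ of law $\mu$, for a law $p$ that does not depend on $w$. A request is \emph{served} if the labels $t,t'$ of its origin and destination satisfy $0<t<t'$. Put $g:=0$ for served requests and $g:=\lambda r\alpha^{-1/d}$ for the others. Each unserved request then adds $\lambda n^{-1/d}$ to $h\calE$. Neither $g_0$ nor $g$ depends on $w$.

\begin{lemma}\label{approx}
For each $\eps>0$ one can choose $\lambda,\kappa,\alpha,s$, depending only on $\eps,d,r$ and $\sup f$, such that $|\bE L_n-hu_N|\leq\eps n^q$ for all large $w$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{approx}]
Given $\sigma$, build a route as follows. For $t=1,\dots,\kappa$, pass through all cells, always moving to an adjacent one. In each cell follow the tour of label $t$, with detours to the stops of served requests that lie in its sites. Moving between cells costs at most $C\kappa h^{1-d}$ in total, and the detours cost at most $Cnh/s$. If $m$ requests are unserved, then by \eqref{holder} they can be added at cost
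\[
Cm^q\leq\lambda n^{-1/d}m+C\lambda^{1-d}n^q .
\]
Consequently
\begin{equation}\label{up}
L_n\leq hU(G)+C\big(\lambda^{1-d}+\kappa\alpha^{-q}+\alpha^{1/d}/s\big)n^q .
\end{equation}

Conversely, let $\theta>0$, take $\kappa$ from Lemma \ref{slots}, and cut a shortest route into $\kappa$ arcs of equal length. Give a site the label $t$ if it contains exactly one stop and that stop is visited on the $t$-th arc. Give all other sites the label $0$. An unserved request either has both stops on one arc or has a stop that shares its site with another stop. The expected number of unserved requests is therefore at most $(\theta+C\alpha s^{-d}+o(1))n$.

Suppose that an arc visits $m\geq1$ stops in a cell $Q$. Keep those maximal subarcs in $Q$ that contain these stops, and join any endpoint in the interior of $Q$ to $\partial Q$. There are at most two such endpoints. By Few's bound on the faces of $Q$, the at most $2m$ resulting endpoints lie on a closed tour of length at most $Chm^{(d-2)/(d-1)}$. Add this tour, together with a second copy of every other edge of it. The resulting graph is connected and has even degrees. So the $m$ stops lie on a closed tour whose length exceeds the length of the arc inside $Q$ by at most $Chm^{(d-2)/(d-1)}$. Moving the stops to the centres of their sites costs a further $Chm/s$.

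We sum over the $\kappa r^dN$ pairs of an arc and a cell. Since there are $2n$ stops, concavity gives
\begin{equation}\label{down}
hu_N\leq\bE L_n+C\big(\lambda\theta+\lambda\alpha s^{-d}+\kappa\alpha^{-1/(d(d-1))}+\alpha^{1/d}/s+o(1)\big)n^q .
\end{equation}
Now choose, in this order, $\lambda$ large, $\theta$ small, $\kappa$, $\alpha$ large and $s$ large. The errors in \eqref{up} and \eqref{down} are then as small as required.
\end{proof}

\section{Moving edges into blocks and the proof of the main result}\label{blocks}
We return to the setting of Proposition \ref{spin}, and letters used in Section 2.1 are now free. We may assume that $|g_0|,|g|\leq1$. Let $B$ be an integer and put $k:=\lfloor N/B\rfloor$. We shall prove that
\begin{equation}\label{goal}
u_B/B\leq u_N/N+o(1)\qquad\text{as }B\to\infty\text{ and }N/B\to\infty .
\end{equation}
Until the end of the proof of Proposition \ref{spin}, and throughout Section \ref{app}, $o(\cdot)$ refers to this limit and \emph{bounded} means bounded independently of $B$ and $N$.

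Let $G=(e_1,\dots,e_{\alpha N})$ have law $\mu^{\otimes\alpha N}$. Let $\sigma$ be a minimizer of $\calE(\cdot,G)$, chosen as a symmetric function of the edges. Independently of $G$, give the vertices i.i.d.\ uniform colours $\xi_v\in\{1,\dots,k\}$. The vertices of one colour form a \emph{block}. Let $\mu^\xi$ be the law of an edge $(u,v,j)$ in which $u$ is uniform on $V$, $v$ is uniform on the block of $u$, and $j$ is independent with law $p$. Both endpoints are uniform on $V$ under $\mu^\xi$.

The plan is to keep $\sigma$ fixed and to replace the \emph{old} edges $e_i$, a few at a time, by \emph{new} edges that lie inside blocks. The new edges will cost $\sigma$ about as much as the old ones. To an observer who does not know $\sigma$, they will look almost like independent samples from $\mu^\xi$. Since such samples form $k$ separate systems of size about $B$, this will give \eqref{goal}.

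Several ingredients are borrowed. Hiding a solution in a graph that still looks typical is the idea of quiet planting \cite{AC08,KZ09}. We remove correlations by revealing a random number of variables, as in \cite{Mo08,RT12}. We also use a spectral form of the regularity lemma \cite{Sz11} and Marton's coupling \cite{Ma86}.

All random variables below take finitely many values. We write $H$ for entropy and $I$ for mutual information. If $\nu$ is a law determined by $O$, then
\[
D(Y\mid O;\nu):=\bE\log\frac{\bP(Y\mid O)}{\nu(Y)}
\]
is the mean relative entropy of the conditional law of $Y$ with respect to $\nu$. It satisfies the chain rule, and it increases by $I(Y;O'\mid O)$ when $O'$ is added to the conditioning. A \emph{density} is a probability density with respect to $\mu$. A \emph{step function} is a function $\phi(\chi_u,\chi_v,j)$ of the edge $(u,v,j)$, where $\chi$ maps $V$ to a finite set of \emph{classes}. We put $\psi(x):=x\log x$.

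Fix $\eps\in(0,1/10)$ and set
\[
\eps':=\eps\log\frac1\eps,\quad \Lambda:=\frac{\log|S|+2\alpha}{\eps},\quad R:=e^{(\Lambda+1)/\eps},\quad \Gamma:=\frac{R+1}{\eps},\quad \tau:=\frac{\eps^2}{2\log^2\Gamma}.
\]
Constants $C$ may depend on $S$ and $\alpha$, but not on $\eps$. Two technical statements, Propositions \ref{smooth} and \ref{equi}, are proved in Section \ref{app}. The first replaces a density by a smoother one without creating much information.

\begin{proposition}\label{smooth}
There are a bounded integer $m_0$ and maps $K\mapsto P_m[K]$, $m\leq m_0$, from densities to densities with values in $[\eps,R+1]$, that have the following properties.
\begin{enumerate}
\item[(i)] For each $\delta>0$, $P_m[K]$ is uniformly within $\delta$ of a step function with a bounded number of classes.
\item[(ii)] For $\nu=\mu$ and for $\nu=\mu^\xi$, $\int|P_m[K]-P_m[K']|\,d\nu$ is at most a bounded multiple of $\int|K-K'|\,d\mu$.
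\item[(iii)] Let $K$ be a random density with $\bE\int\psi(K)\,d\mu\leq\Lambda$. There are a non-random $m\leq m_0$ and a random variable $\Delta$ with $\bE\Delta\leq4\eps'$ such that $P:=P_m[K]$ satisfies
\[
\int(P-K)\log Q\,d\mu\leq\Delta,\qquad\Big|\int(P-K)\,g(\cdot,\sigma)\,d\mu\Big|\leq\Delta
\]
for every $Q$ in the convex hull of the range of $P_m$ and every $\sigma\in S^V$.
\end{enumerate}
\end{proposition}

\subsection{The replacement procedure}
At each stage the current graph $\calG$ consists of the old edges $e_1,\dots,e_a$, for some $a$, and of the new edges created so far. Let $Z$ list the colours, followed by these new edges in order of creation. We shall introduce some auxiliary random indices. Each is uniform on its range and is drawn independently of everything that precedes it. We denote the collection of all of them by $\zeta$.

Two symmetries hold at every stage. The edges $e_1,\dots,e_a$ are exchangeable given $(\sigma,\zeta,Z)$, and the law of $(G,\zeta,Z)$ is invariant under permutations of the colour names. By the first symmetry,
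\[
\iota(l):=D(e_{l+1}\mid\sigma,\zeta,Z,e_1,\dots,e_l;\mu),\qquad0\leq l<a,
\]
is non-negative and non-decreasing in $l$. Put $z:=\lceil\Lambda/\tau\rceil$ and $b_t:=\lfloor\eps^tN\rfloor$ for $1\leq t\leq z+1$. If $a<b_1$, we delete the remaining old edges and stop. Otherwise we perform one of the following rounds.

\smallskip
\noindent\emph{Deletion round.} If $\iota(a-b_{z+1})>\Lambda$, delete the last $b_{z+1}$ old edges.

\smallskip
\noindent\emph{Replacement round.} Otherwise there is $t\leq z$ with
\begin{equation}\label{flat}
\iota(a-b_{t+1})-\iota(a-b_t)\leq\tau .
\end{equation}
Put $a':=a-b_t$, $s:=b_{t+1}$ and $b:=b_t-2s$. Call $e_{a'+1},\dots,e_{a'+b}$ the \emph{batch}, and call the last $2s$ old edges \emph{spare}. Draw $\ell\in\{0,\dots,s-1\}$ and put
\[
W:=(\sigma,\ \zeta,\ Z,\ e_1,\dots,e_{a'},\ \text{the first $\ell$ spare edges}).
\]
Let $K$ be the conditional density of an edge of the batch given $W$. Then
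\begin{equation}\label{Kent}
\bE\int\psi(K)\,d\mu=\bE\,\iota(a'+\ell)\leq\min\{\Lambda,\iota(a')+\tau\}.
\end{equation}
Let $P:=P_m[K]$, with $m$ given by Proposition \ref{smooth}(iii). Draw new edges $e^*_1,\dots,e^*_b$, conditionally i.i.d.\ given everything so far, with law
\begin{equation}\label{newlaw}
\frac{P\,\mu^\xi}{\int P\,d\mu^\xi}.
\end{equation}
Finally, delete the batch and the spare edges.

\smallskip
The density $K$ is a symmetric function of $e_1,\dots,e_{a'}$ and does not depend on the colour names, so both symmetries persist. The choices of the type of round, of $t$ and of $m$ are non-random. Each round removes at least $b_{z+1}$ old edges, so the number of rounds is bounded.

To analyse a replacement round we give the observer some side information $\Pi$, which is forgotten after the round. It has two parts.
\begin{itemize}
\item Put $s_1:=\lfloor\eps b/\log\Gamma\rfloor$ and draw $\ell_1\in\{0,\dots,s_1-1\}$. The observer sees \emph{test edges} $y_1,\dots,y_{\ell_1}$, which are conditionally i.i.d.\ of law $P\mu$ given everything else.
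\item Put $\delta_0:=\eps/(12\log\Gamma)$. Choose, as a function of $P$, a step function $\phi(\chi_u,\chi_v,j)$ uniformly within $\delta_0$ of $P$. By Proposition \ref{smooth}(i), we can take the classes in a fixed set $\calX$ and the table $\phi$ in a fixed set, both of bounded size. Put $s_2:=\lceil N/\sqrt B\rceil$, and draw $\ell_2\in\{0,\dots,s_2-1\}$ and vertices $w_1,\dots,w_{s_2}$. The observer sees $\Theta:=(\phi,\chi_{w_1},\dots,\chi_{w_{\ell_2}})$, which has at most $e^{o(N)}$ possible values.
\end{itemize}
For $0\leq i\leq b$, let $\calG_i$ consist of the earlier new edges, the old edges $e_1,\dots,e_{a'+b-i}$, and $e^*_1,\dots,e^*_i$. For $i<b$, let $O_i$ consist of $\xi$, $\zeta$, $\Pi$ and the edges common to $\calG_i$ and $\calG_{i+1}$. Put $\bar P_i:=\bE(P\mid O_i)$.

The next proposition says that these densities look the same inside the blocks as they do on the whole vertex set.

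\begin{proposition}\label{equi}
In each replacement round,
\begin{equation}\label{equi1}
\bE\Big|\int A\,d\mu^\xi-\int A\,d\mu\Big|=o(1)\qquad\text{for }A=P,\ \psi(P)\text{ and }P\,g(\cdot,\sigma).
\end{equation}
Moreover, uniformly in $i<b$,
\begin{equation}\label{equi2}
\bE\int\psi(\bar P_i)\,d\mu^\xi\leq\bE\int\psi(\bar P_i)\,d\mu+\eps+o(1).
\end{equation}
\end{proposition}

\subsection{Keeping track of the entropy}
For a list of old and new edges, let $\nu$ denote the product law with a factor $\mu$ for each old edge and a factor $\mu^\xi$ for each new edge. Define
\[
\Phi:=D(\calG\mid\xi,\zeta;\nu),\qquad\Psi:=D(\calG\mid\sigma,\xi,\zeta;\nu).
\]
Initially $\Phi=0$ and $\Psi=I(G;\sigma)\leq N\log|S|$. Deleting edges increases neither quantity. By the chain rule, deleting the old edges with index greater than $l$ lowers $\Psi$ by $\iota(l)+\dots+\iota(a-1)$.

\begin{lemma}\label{round}
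For large $B$ and $N/B$, a replacement round increases $\Psi$ by at most $2b$ and $\Phi$ by at most $6\eps'b+o(N)$. Each of its new edges satisfies
\[
\bE g(e^*,\sigma)\leq\bE g(e_1,\sigma)+4\eps'+o(1).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{round}]
By \eqref{equi1}, the denominator in \eqref{newlaw} tends to $1$ in mean. Hence $\bE g(e^*,\sigma)=\bE\int P\,g(\cdot,\sigma)\,d\mu+o(1)$. Also $\bE\int K\,g(\cdot,\sigma)\,d\mu=\bE g(e_1,\sigma)$, because the old edges are exchangeable given $\sigma$. The last assertion now follows from Proposition \ref{smooth}(iii).

Similarly, \eqref{equi1}, Proposition \ref{smooth}(iii) with $Q=P$, and \eqref{Kent} give
\begin{align*}
D(e^*\mid W;\mu^\xi)&=\bE\int P\log P\,d\mu+o(1)\leq\bE\int K\log P\,d\mu+4\eps'+o(1)\\
&\leq\bE\int\psi(K)\,d\mu+4\eps'+o(1)\leq\iota(a')+2 .
\end{align*}
Adding the new edges thus raises $\Psi$ by at most $b(\iota(a')+2)$, while the deletions lower it by at least $b\,\iota(a')$.

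We turn to $\Phi$. Put $\Phi_i:=D(\calG_i\mid\xi,\zeta,\Pi;\nu)$. Given $W$, the test edges are independent of $\calG_0$ and have densities at most $\Gamma$. Therefore
\[
I(\calG_0;\Pi\mid\xi,\zeta)\leq s_1\log\Gamma+o(N)\leq\eps b+o(N).
\]
So $\Phi_0$ exceeds the value of $\Phi$ before the round by at most $\eps b+o(N)$. The value after the round is at most $\Phi_b$. With $e:=e_{a'+b-i}$, the chain rule gives
\begin{equation}\label{swap}
\Phi_{i+1}-\Phi_i=D(e^*_{i+1}\mid O_i;\mu^\xi)-D(e\mid O_i;\mu).
\end{equation}
By \eqref{equi1} and \eqref{equi2},
\begin{equation}\label{newcost}
D(e^*_{i+1}\mid O_i;\mu^\xi)=\bE\int\psi(\bar P_i)\,d\mu^\xi+o(1)\leq\bE\int P\log\bar P_i\,d\mu+\eps+o(1).
\end{equation}

Let $W^+$ cons:= $W$ together with the edges of the batch that precede $e$, and let $K^+$ be the conditional density of $e$ given $W^+$. Fewer than $a-s$ old edges appear in $W^+$. So \eqref{flat} and Pinsker's inequality give
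\[
\bE\int|K^+-K|\,d\mu\leq\sqrt{2\tau}=\eps/\log\Gamma .
\]
Given $W^+$, the edge $e$ is independent of $O_i$. Moreover $\bar P_i$ is a density determined by $O_i$, it lies in the convex hull of the range of $P_m$, and $|\log\bar P_i|\leq\log\Gamma$. It follows that
\begin{align*}
D(e\mid O_i;\mu)&\geq\bE\log\bar P_i(e)=\bE\int K^+\log\bar P_i\,d\mu\\
&\geq\bE\int K\log\bar P_i\,d\mu-\eps\geq\bE\int P\log\bar P_i\,d\mu-4\eps'-\eps .
\end{align*}
By \eqref{newcost}, the difference \eqref{swap} is at most $4\eps'+2\eps+o(1)$. Summing over $i$ and using $3\eps\leq2\eps'$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{spin}]
We first count the old edges that are never replaced. Each edge removed in a deletion round lowers $\Psi$ by at least $\Lambda$. Since $\Psi\geq0$, Lemma \ref{round} shows that there are at most $(N\log|S|+2\alpha N)/\Lambda=\eps N$ such edges. A replacement round loses $2s\leq3\eps b$ spare edges, and at most $\eps N$ edges are lost at the end. The final graph $\calG^*$ therefore consists of $M$ new edges, where $\alpha N-C\eps N\leq M\leq\alpha N$. By Lemma \ref{round},
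\begin{equation}\label{final}
\bE U(\calG^*)\leq\bE\calE(\sigma,\calG^*)\leq u_N+C\eps'N+o(N),\qquad\Phi\leq C\eps'N+o(N).
\end{equation}

Let $G^\circ$ consist of $M$ edges that are i.i.d.\ of law $\mu^\xi$ given $\xi$. Changing one edge changes $U$ by at most $2$. Conditionally on $(\xi,\zeta)$, apply \eqref{azuma} and the variational formula for relative entropy. This yields, for every $t>0$,
\[
t\big(\bE U(G^\circ)-\bE U(\calG^*)\big)\leq\Phi+t^2M/2 .
\]
Optimizing over $t$ and using \eqref{final}, we get
\begin{equation}\label{null}
\bE U(G^\circ)\leq u_N+C\sqrt{\eps'}N+o(N).
\end{equation}

Now $U(G^\circ)$ is a sum over the blocks. Given that a block has $N'$ vertices and $M'$ edges, its expected contribution differs from $u_B$ by at most
\[
|M'-\alpha B|+(1+4\alpha)|N'-B| .
\]
To see this, first change the number of edges to $\alpha B$. Then couple the edges on nested vertex sets of sizes $N'$ and $B$ so that each differs with probability at most $2|N'-B|/B$. The displayed bound has mean at most $C\eps B+o(B)$. Hence $\bE U(G^\circ)\geq ku_B-C\eps N-o(N)$. Since $kB/N\to1$ and $\eps$ is arbitrary, this and \eqref{null} prove \eqref{goal}.

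Finally, let $B\to\infty$ along a sequence that attains $\limsup u_B/B$, and let $N$ grow much faster along a sequence that attains $\liminf u_N/N$. By \eqref{goal}, the two limits are equal.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Suppose first that $f$ is constant on products of districts. In the notation of Lemma \ref{approx},
\[
\frac{hu_N}{n^q}=\frac1{r\alpha^q}\,\frac{u_N}N ,
\]
and this converges by Proposition \ref{spin}. Consecutive integers of the form $\alpha w^d$ have ratio tending to one. So \eqref{holder} and Lemma \ref{approx} show that the upper and lower limits of $n^{-q}\bE L_n$ differ by at most $2\eps$. Thus $n^{-q}\bE L_n$ has a limit $\gamma(f)$. Permuting the districts only renames the elements of $\Sigma$, so it does not change this limit.

Requests with densities $f$ and $f'$ can be coupled so that each differs with probability $\|f-f'\|_1/2$. By \eqref{holder} and Jensen's inequality, the two values of $n^{-q}\bE L_n$ differ by at most $C\|f-f'\|_1^q$. The existence of the limit, and its invariance, therefore extend to every $f$ by approximation in $L^1$. The continuity bound follows as well. The limit is positive because a route visits all the origins, and a tour of the origins has length of order $n^q$ \cite{BHH}.

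Consider the set of lists of $n$ requests for which $L_n$ is at most its median. The Hamming distance to this set has differences bounded by one, and it vanishes with probability at least $1/2$. By \eqref{azuma}, for fixed $\theta>0$ and large $n$, it exceeds $\theta n$ with probability at most $e^{-\theta^2n}$. The same holds for the set on which $L_n$ is at least its median. By \eqref{holder}, $n^{-q}L_n$ is within $C\theta^q$ of its median with probability at least $1-2e^{-\theta^2n}$. Since $n^{-q}L_n$ is bounded, its median also tends to $\gamma(f)$. This proves the tail bound, and almost sure and $L^1$ convergence follow. \qed

\section{Appendix}\label{app}

\subsection{Proof of Proposition \ref{smooth}}
Put $\hat K:=\min\{K,R\}$. For each mark $j$, regard $\hat K(\cdot,\cdot,j)$ as an integral operator on $L^2(V)$, with the uniform probability measure on $V$. Its Hilbert--Schmidt norm is at most $R$. Define, mark by mark,
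\[
K_m:=\hat K-\hat K\,(1-R^{-2}\hat K^*\hat K)^m .
\]
Let $K_m^\flat$ be $K_m$ truncated pointwise to $[0,R]$, and put
\[
\theta:=\frac{1-\eps}{\max\{1,\int K_m^\flat\,d\mu\}},\qquad P_m[K]:=\theta K_m^\flat+1-\theta\int K_m^\flat\,d\mu .
\]
This is a density with values in $[\eps,R+1]$. It suffices to prove (i) and (ii) for $K_m$.

We can write $K_m=\hat KA\hat K$, where the Hilbert--Schmidt norm of $A$ is bounded in terms of $m$ and $R$. Thus $K_m(u,v)=\langle\hat K(u,\cdot),A\hat K(\cdot,v)\rangle$. Approximate $A$ in operator norm by keeping a bounded number of its singular values. Then classify the vertices by the rounded inner products of their rows and columns with the corresponding singular vectors. This proves (i).

Each value $K_m(u,v)$ is a fixed linear combination of averages of products $\hat K(u,x_1)\hat K(x_2,x_1)\cdots\hat K(x_l,v)$. Change the factors one at a time. We find that $|K_m-K'_m|(u,v)$ is at most a bounded multiple of the sum of three averages of $|K-K'|$: over row $u$, over column $v$, and over all pairs. Both endpoints are uniform under $\nu$, so (ii) follows.

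For (iii), call a uniformly bounded family of functions \emph{tame} if the following holds for each $\delta>0$. For each mark, every member is uniformly within $\delta$ of a sum $\sum_lc_l\,F_l(u)F'_l(v)$ with $|F_l|,|F'_l|\leq1$ and with $\sum|c_l|$ bounded, uniformly over the family. Tameness passes to convex hulls. By the Weierstrass theorem, it also passes to compositions with a continuous function. Therefore the following functions form a tame family $\mathcal T_m$:
\[
1,\qquad g(\cdot,\sigma),\qquad\log Q,\qquad K_m-K_m^\flat ,
\]
where $\sigma$ and $K$ are arbitrary and $Q$ is in the convex hull of the range of $P_m$.

A singular value $x$ of $\hat K$ gives the singular value $x(1-x^2/R^2)^m\leq R/\sqrt m$ of $\hat K-K_m$. Put $\delta_1:=\eps/(5\log\Gamma)$. By tameness, we can choose $m_1<m_2<\cdots$, independently of $N$, so that
\[
\Big|\int F\,(\hat K-K_{m_{i+1}})\,d\mu\Big|\leq\delta_1^2\qquad\text{for all }F\in\mathcal T_{m_i}\text{ and all }K .
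\]
The $K_m$ have common singular vectors, and their singular values increase with $m$. So the numbers $d_i:=\|K_{m_{i+1}}-K_{m_i}\|_{L^2(\mu)}$ satisfy $\sum d_i^2\leq R^2$. Hence $\bE d_i\leq\delta_1$ for some $i\leq R^2/\delta_1^2+1$. We take $m:=m_i$.

Let $E:=K_m-K_m^\flat$. Since $0\leq\hat K\leq R$, we have $E^2\leq E\,(K_m-\hat K)$ pointwise. Thus $\|E\|_2^2\leq d_i\|E\|_2+\delta_1^2$, which gives $\|E\|_2\leq d_i+\delta_1$. Let $\eta$ be the supremum of $|\int F(K_m^\flat-\hat K)\,d\mu|$ over $F=1$, $F=g(\cdot,\sigma)$ and $F=\log Q$. Then $\eta\leq(2d_i+\delta_1)\log\Gamma+\delta_1^2$, so $\bE\eta\leq\eps$. Also $\rho:=\int(K-\hat K)\,d\mu$ satisfies $\bE\rho\leq(\Lambda+1)/\log R=\eps$.

The function $K-\theta\hat K$ is non-negative, with integral at most $\eps+\eta+\rho$. Write
\[
P-K=\theta(K_m^\flat-\hat K)+\Big(1-\theta\int K_m^\flat\,d\mu\Big)-(K-\theta\hat K).
\]
The middle term is a constant in $[0,\eps+2\eta+\rho]$. Since $\int\log Q\,d\mu\leq0$, $\log Q\geq\log\eps$ and $|g|\leq1$, we obtain
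\begin{gather*}
\int(P-K)\log Q\,d\mu\leq\eta+(\eps+\eta+\rho)\log\frac1\eps,\\
\Big|\int(P-K)\,g(\cdot,\sigma)\,d\mu\Big|\leq2\eps+2\rho+4\eta .
\end{gather*}
So (iii) holds with $\Delta:=(\eps+\rho+2\eta)\log(1/\eps)$. \qed

\subsection{Proof of Proposition \ref{equi}}
The blocks are exchangeable, but we must rule out that they spontaneously split into groups that behave differently. We shall show that such a split could be made independent of the process by changing $o(N)$ of its choices, and that so small a change hardly affects $P$ or $\bar P_i$.

Fix a replacement round and an index $i<b$, both of which may depend on $B$ and $N$. Write $O:=O_i$ and $\bar P:=\bar P_i$. Put $\omega:=(G,\zeta)$. From now on $Z=(Z_1,Z_2,\dots)$ lists the colours, the new edges of earlier rounds, the edges $e^*_1,\dots,e^*_i$, and the test edges $y_1,\dots,y_{\ell_1}$ of the present round. It has at most $CN$ entries, and $P$, $O$ and $\bar P$ are functions of $(\omega,Z)$.

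Let $q_l$ be the conditional law of $Z_l$ given $\omega$ and the earlier entries. Let $\nu_l$ be the uniform law, $\mu^\xi$ or $\mu$, according as $Z_l$ is a colour, a new edge or a test edge. Then $q_l\leq\Gamma\nu_l$. When $Z'$ is a second list, a prime means that a function of $(\omega,Z)$ is evaluated at $(\omega,Z')$.

\begin{lemma}\label{couple}
Let $T$ be a function of $(\omega,Z)$ with $H(T)=o(N)$. One can construct $Z'$, independent of $T$ given $\omega$, such that $(\omega,Z')$ has the same law as $(\omega,Z)$ and
\[
\frac1N\,\bE\#\{v:\xi_v\neq\xi'_v\}+\bE\int|P-P'|\,d\mu+\bE\int|\bar P-\bar P'|\,d\mu=o(1).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{couple}]
Let $p_l$ be the conditional law of $Z_l$ given $\omega$, $T$ and the earlier entries. Sample $(\omega,T)$. Then sample the pairs $(Z_l,Z'_l)$ successively from the maximal coupling of $p_l$ and $q'_l$ in which the two entries are independent when they differ. This gives the stated laws and independence. Put $d_l:=\|p_l-q'_l\|_{TV}$. By Pinsker's inequality and the chain rule,
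\begin{equation}\label{marton}
\bE\sum_l\|p_l-q_l\|_{TV}\leq\sqrt{CN\,H(T)}=o(N).
\end{equation}

\emph{Step 1: few disagreements carry little information.} Let $\tilde Z$ and $\tilde Z'$ be the parts of the two lists that precede some round, or the whole lists. We claim that if $\bE\sum d_l=o(N)$ over this part, then
\begin{equation}\label{info}
I(\omega;\tilde Z'\mid\tilde Z)=o(N).
\end{equation}
Choose $x=o(1)$ with $x>0$ and $\bE\sum d_l\leq xN$. Given $(\omega,T,\tilde Z)$, the law of $\tilde Z'$ is the product of the transition probabilities $c_l$ from $Z_l$ to $Z'_l$ used in the coupling. Compare it with the law
\[
\prod_l\big[(1-x)\1\{Z'_l=Z_l\}+x\nu'_l(Z'_l)\big],
\]
which does not involve $(\omega,T)$. The mean relative entropy between the two laws bounds the left side of \eqref{info}. When $Z'_l\neq Z_l$ we have $c_l\leq\Gamma\nu'_l(Z'_l)/d_l$. The relative entropy is therefore at most
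\[
CN\log\frac1{1-x}+\bE\sum_ld_l\log\frac{\Gamma}{xd_l}\leq CNx+Nx\log\frac{\Gamma}{x^2}=o(N),
\]
where we used $d\log(x/d)\leq x$.

\emph{Step 2: the lists stay close.} For any random variables $Y=(Y_1,\dots,Y_h)$, $X$ and $X'$, subadditivity of entropy gives
\begin{equation}\label{spread}
\sum_{l=1}^hI(Y_l;X'\mid X)\leq\Big[\sum_{l=1}^hH(Y_l\mid X)-H(Y\mid X)\Big]+I(Y;X'\mid X).
\end{equation}
We show that $\bE\sum d_l=o(N)$ by induction on the rounds. For the colours, $q_l=q'_l$, and \eqref{marton} suffices. Suppose that the bound holds up to the start of some replacement round, and use the notation of that round. Apply \eqref{spread} with $X=W$ and $X'=W'$, taking for $Y$ the first $h=o(N)$ edges of the batch. Because $\ell$ is uniform, \eqref{flat} shows that the bracket equals
\[
\sum_{l=0}^{h-1}\bE\big[\iota(a'+\ell+l)-\iota(a'+\ell)\big]\leq h^2\tau/s=o(h).
\]
The last term of \eqref{spread} is at most the left side of \eqref{info}. We can choose $h=o(N)$, with $h\to\infty$, so that this is also $o(h)$. Then $I(Y_l;W'\mid W)=o(1)$ for some $l$.

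The pairs $(Y_l,W)$ and $(Y_l,W')$ have the same law, so $I(Y_l;W\mid W')$ has the same value. By Pinsker's inequality, both $K$ and $K'$ are close to the conditional density of $Y_l$ given $(W,W')$. Hence $\bE\int|K-K'|\,d\mu=o(1)$. By Proposition \ref{smooth}(ii),
\[
\bE\int|P-P'|\,d(\mu+\mu^\xi)=o(1).
\]

Suppose that $\xi$ and $\xi'$ differ at $x$ vertices, and let $V_c$ and $V'_c$ be their blocks of colour $c$. By Cauchy--Schwarz,
\[
1-\|\mu^\xi-\mu^{\xi'}\|_{TV}\geq\sum_c\frac{|V_c\cap V'_c|^2}{N|V_c\cup V'_c|}\geq\frac{(N-x)^2}{N(N+x)}\geq1-\frac{3x}N .
\]
It follows that $\bE\|q_l-q'_l\|_{TV}=o(1)$ for the new edges of this round, and for the test edges if it is the last round. Together with \eqref{marton}, this completes the induction, since the number of rounds is bounded. In particular, \eqref{info} holds for the whole lists.

\emph{Step 3: the observer's estimates stay close.} Let $Y$ consist of $h=o(N)$ further test edges, conditionally i.i.d.\ of law $P\mu$ given $(\omega,Z,Z')$. Apply \eqref{spread} with $X=O$ and $X'=O'$. The relative entropy of the next test edge, given the observer's data, lies in $[0,\log\Gamma]$. It is non-decreasing in the number of test edges already seen. Since $\ell_1$ is uniform, the bracket is at most $h^2(\log\Gamma)/s_1=o(h)$. Also, $O$ contains $Z$ and is a function of $(\omega,Z)$, so
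\[
I(Y;O'\mid O)\leq I(\omega;Z'\mid Z)+H(\Theta')=o(N).
\]
Choosing $h$ as before gives $I(Y_1;O'\mid O)=o(1)$.

Thus $\bE(P\mid O,O')-\bar P\to0$ in $L^2(\bP\otimes\mu)$, by Pinsker's inequality and boundedness. By Step 2, also $\bE(P'\mid O,O')-\bar P\to0$. Now $\bar P'=\bE(P'\mid O')$ is an orthogonal projection of $\bE(P'\mid O,O')$, and it has the same norm as $\bar P$. By Pythagoras, $\bar P'-\bE(P'\mid O,O')\to0$. This proves the lemma.
\end{proof}

Let $A$ be a bounded function of an edge that depends on $(\omega,Z)$. Call $A$ \emph{stable} if it is unchanged by renaming the colours and if $\bE\int|A-A'|\,d\mu=o(1)$ in the coupling of Lemma \ref{couple}, for every choice of $T$.

\begin{lemma}\label{diag}
Let $A$ be stable and let $\delta>0$. Suppose that $\hat A$ is a bounded step function, depending on $(\omega,Z)$, with a bounded number of classes. If $E:=(|A-\hat A|-\delta)_+$ satisfies $\bE\int E\,d(\mu+\mu^\xi)=o(1)$, then
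\[
\bE\Big|\int A\,d\mu^\xi-\int A\,d\mu\Big|\leq3\delta+o(1).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{diag}]
Let $T$ be any set of colours chosen as a function of $(\omega,Z)$. Let $V_T$ be the union of the corresponding blocks, and put $x_T:=|V_T|/N$. We first show that
\begin{equation}\label{sample}
\Delta_T:=\Big|\int A\,\1\{u,v\in V_T\}\,d\mu-x_T^2\int A\,d\mu\Big|\quad\text{satisfies}\quad\bE\Delta_T=o(1).
\end{equation}
Since $B\to\infty$, we have $\bE\sum_c\big||V_c|-N/k\big|=o(N)$. So we may replace $x_T$ by $|T|/k$. Also $H(T)\leq k\log2=o(N)$. By Lemma \ref{couple} and stability, we may therefore replace $(A,\xi)$ by $(A',\xi')$ while keeping $T$.

Given $(\omega,T)$, the law of $(A',\xi')$ is unchanged if we apply an independent uniform permutation to the colours of $\xi'$. The four endpoints of two independent $\mu$-edges have distinct colours with probability $1-o(1)$, because $k\to\infty$. In that case, the indicators that their permuted colours lie in $T$ are, up to $C/k$ in total variation, independent with mean $|T|/k$. A second moment computation now gives \eqref{sample}.

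Next, sort the colours into a bounded number of groups according to the rounded frequencies of the classes of $\hat A$ in their blocks. We round so finely that the averages of $\hat A$ over $V_c\times V_{c'}\times J$ vary by at most $\delta$ as $c$ and $c'$ range over one group. The case $c=c'$ is included. For a non-empty group $T$ this gives
\[
\Big|\int\hat A\,\1\{u\in V_T\}\,d\mu^\xi-\frac1{x_T}\int\hat A\,\1\{u,v\in V_T\}\,d\mu\Big|\leq\delta x_T ,
\]
and hence
\[
\Big|\int A\,\1\{u\in V_T\}\,d\mu^\xi-x_T\int A\,d\mu\Big|\leq3\delta x_T+\int E\,d\mu^\xi+\frac1{x_T}\Big(\int E\,d\mu+\Delta_T\Big).
\]
The left side is also at most $2x_T\sup|A|$. We use the first bound when $x_T\geq\eta$ and the second when $x_T<\eta$. Summing over the groups and letting $\eta\to0$ slowly proves the lemma.
\end{proof}

The functions $P$, $\psi(P)$ and $P\,g(\cdot,\sigma)$ are stable by Lemma \ref{couple}. By Proposition \ref{smooth}(i), they satisfy the hypothesis of Lemma \ref{diag} for every $\delta>0$; for the last one, we include $\sigma_v$ in the class of $v$. This proves \eqref{equi1}.

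The function $\psi(\bar P)$ is also stable, and it remains to approximate it by a step function. Fix a vertex $v$. Since $\ell_2$ and the $w_l$ are uniform, the chain rule gives
\[
\frac1N\sum_{u\in V}I(\chi_u;\chi_v\mid O)\leq\frac{\log|\calX|}{s_2}.
\]
The measure $\mu^\xi$ is determined by $O$. On blocks of size at least $B/2$ it is at most $(2N/B)\mu$, and the other blocks have expected mass $o(1)$. Since $N/(Bs_2)\leq B^{-1/2}$, Pinsker's inequality shows that the conditional law of $(\chi_u,\chi_v)$ given $O$ is within $o(1)$ of the product of its marginals. This holds on average under both $\mu$ and $\mu^\xi$.

Let $\pi_v$ be the conditional law of $\chi_v$ given $O$, and recall that $O$ contains the table $\phi$. Up to an error that is $o(1)$ in mean under both measures, $\bar P(u,v,j)$ is therefore within $\delta_0$ of
\[
\sum_{x,y\in\calX}\phi(x,y,j)\,\pi_u(x)\,\pi_v(y).
\]
Rounding the vectors $\pi_v$ turns this sum, with a further error $\delta_0$, into a step function with a bounded number of classes. We truncate that function to $[\eps,R+1]$, an interval on which $\psi$ has Lipschitz constant at most $2\log\Gamma$. Lemma \ref{diag} then applies to $\psi(\bar P)$ with $\delta=4\delta_0\log\Gamma=\eps/3$, and this proves \eqref{equi2}. \qed

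\begin{thebibliography}{99}

\bibitem{AC08} D. Achlioptas and A. Coja-Oghlan, Algorithmic barriers from phase transitions, \emph{Proc. 49th FOCS} (2008), 793--802.

\bibitem{BGT13} M. Bayati, D. Gamarnik and P. Tetali, Combinatorial approach to the interpolation method and scaling limits in sparse random graphs, \emph{Ann. Probab.} 41 (2013), 4080--4115.

\bibitem{BHH} J. Beardwood, J. H. Halton and J. M. Hammersley, The shortest path through many points, \emph{Proc. Cambridge Philos. Soc.} 55 (1959), 299--327.

\bibitem{CGGK} J. T. Cox, A. Gandolfi, P. S. Griffin and H. Kesten, Greedy lattice animals I: upper bounds, \emph{Ann. Appl. Probab.} 3 (1993), 1151--1169.

\bibitem{F55} L. Few, The shortest path and the shortest road through $n$ points, \emph{Mathematika} 2 (1955), 141--144.

\bibitem{G26} D. Gamarnik, The satisfiability conjecture for random $k$-SAT formulas. Human-friendly exposition of the recent OpenAI resolution, arXiv:2611.10139 (2026).

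\bibitem{GT02} F. Guerra and F. L. Toninelli, The thermodynamic limit in mean field spin glass models, \emph{Comm. Math. Phys.} 230 (2002), 71--79.

\bibitem{H85} M. Haimovich, On the asymptotic properties of Euclidean dial-a-ride routing, Working Paper OR 145-85, Operations Research Center, MIT (1985).

\bibitem{KZ09} F. Krzakala and L. Zdeborov\'a, Hiding quiet solutions in random constraint satisfaction problems, \emph{Phys. Rev. Lett.} 102 (2009), 238701.

\bibitem{Ma86} K. Marton, A simple proof of the blowing-up lemma, \emph{IEEE Trans. Inform. Theory} 32 (1986), 445--446.

\bibitem{M89} C. McDiarmid, On the method of bounded differences, in \emph{Surveys in Combinatorics}, Cambridge University Press (1989), 148--188.

\bibitem{Mo08} A. Montanari, Estimating random variables from random sparse observations, \emph{Eur. Trans. Telecommun.} 19 (2008), 385--403.

\bibitem{RT12} P. Raghavendra and N. Tan, Approximating CSPs with global cardinality constraints using SDP hierarchies, \emph{Proc. 23rd SODA} (2012), 373--387.

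\bibitem{R93} W. T. Rhee, A matching problem and subadditive Euclidean functionals, \emph{Ann. Appl. Probab.} 3 (1993), 794--801.

\bibitem{S78} D. M. Stein, An asymptotic, probabilistic analysis of a routing problem, \emph{Math. Oper. Res.} 3 (1978), 89--101.

\bibitem{Sz11} B. Szegedy, Limits of kernel operators and the spectral regularity lemma, \emph{European J. Combin.} 32 (2011), 1156--1167.

\bibitem{Y98} J. E. Yukich, \emph{Probability Theory of Classical Euclidean Optimization Problems}, Lecture Notes in Mathematics 1675, Springer (1998).

\end{thebibliography}

\end{document}
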